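\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The long-time tail of a tagged particle\\ in the symmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract.}
We consider a tagged particle in the symmetric simple exclusion process on $\Z^d$, $d\ge2$, in equilibrium at an arbitrary density. We prove that its velocity autocorrelation function is asymptotic to $-a\,t^{-d/2-1}$, and we compute $a>0$ in terms of the self-diffusion coefficient and its derivative. The value is the one suggested by mode-coupling heuristics. We also find the $t^{-d/2}$ term in the relaxation of local observables of the environment seen from the particle. The proof resembles in outline the method by which Ben-Artzi, Marahrens and Neukamm bound the corrector of stochastic homogenization without a maximum principle. A spectral gap inequality reduces the problem to a sensitivity estimate, which we obtain by perturbing a constant-coefficient system and using slowly varying weights. As applications, we find the subleading terms of the mean square displacement, show that a stationary corrector exists exactly when $d\ge3$, and prove a quenched invariance principle.

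\tableofcontents

\section{Introduction}

This paper concerns the long-time behaviour of the evolution equation
\begin{equation}\label{eq:main}
\partial_tu_t+Hu_t=0,\qquad H=\sum_b(1-S_b)+\sum_{|e|=1}(1-\eta(e))(1-\Theta_e),
\end{equation}
for a function $u_t$ of a configuration $\eta\in\{0,1\}^{\Z^d\setminus\{0\}}$, $d\ge2$. It arises as follows. Particles on $\Z^d$ try to jump to each neighbouring site at rate one, and jumps to occupied sites are suppressed. One particle is tagged. Let $X_t$ be its position, with $X_0=0$, and let $\eta_t$ be the configuration of the other particles in the frame attached to it. Then $\eta_t$ is a Markov process with generator $-H$. The operator $S_b$ exchanges the two ends of a bond $b$, and $\Theta_e$ shifts the frame by $e$; see Section~\ref{S:frame}. We start the process from the Bernoulli product measure of density $\rho\in(0,1)$, which is reversible. We write $\av\cdot$ for this measure and put $\chi=\rho(1-\rho)$.

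The mean velocity of the tagged particle in direction $e_1$ is $V=\eta(-e_1)-\eta(e_1)$. The function $K(t)=\av{Ve^{-tH}V}$ determines the mean square displacement:
\begin{equation}\label{eq:msd}
\EE\big[(X^1_t)^2\big]=2(1-\rho)t-2\int_0^t(t-s)K(s)\,ds .
\end{equation}
Thus $-K$ is the \emph{velocity autocorrelation function}, and
\[
D=D(\rho)=1-\rho-\int_0^\infty K(s)\,ds
\]
is the \emph{self-diffusion coefficient}. The problem is to determine how $K$ decays. Our answer is contained in Theorems~\ref{T1} and~\ref{T2}, which we preview here.

\smallskip
{\bf The first result} describes the relaxation of a local observable $f$. If $\bar f(\rho)$ is its mean at density $\rho$, then
\[
\Var(e^{-tH}f)=\frac{\chi\,\bar f'(\rho)^2+o(1)}{(8\pi(1+D)t)^{d/2}} .
\]

{\bf The second result} treats $f=V$, for which this leading term vanishes. We show that
\[
K(t)=\frac{2\pi\chi\,\alpha^2+o(1)}{(4\pi(1+D)t)^{d/2+1}},\qquad
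\alpha=\frac{1-D(\rho)}{\rho}-D'(\rho)\ \ge1 .
\]
Both results hold for all $d\ge2$ and all $\rho\in(0,1)$.

\medskip
{\bf Applications and relation to long-time tails.}
Algebraic decay of velocity correlations was discovered in simulations of fluids by Alder and Wainwright \cite{AW}. It is usually explained by the coupling of the velocity to conserved fields. When the particle number is the only conserved quantity, the expected power is $t^{-d/2-1}$; see \cite{vB,Sp} for background.

For the exclusion process the heuristic argument, which plays no part in our proofs, runs as follows. By Quastel's hydrodynamic equation for coloured particles \cite{Qu}, the law $p$ of a tracer in a density profile $\varrho$ solves
\[
\partial_tp=\nabla\cdot\Big(D(\varrho)\nabla p+p\,\frac{1-D(\varrho)}{\varrho}\nabla\varrho\Big).
\]
Its mean velocity is therefore $-\alpha\nabla\varrho$. Density fluctuations have variance $\chi$ and, seen from the tracer, relax with diffusivity $1+D$. This suggests
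\[
K(t)\approx\chi\alpha^2\int_{\R^d}k_1^2\,e^{-(1+D)|k|^2t}\,\frac{dk}{(2\pi)^d},
\]
which is exactly Theorem~\ref{T2}. One consequence is that in the plane the mean square displacement exceeds $2Dt$ by an explicit multiple of $\log t$. Another is that the invariance principle holds for almost every fixed initial configuration.

\medskip
{\bf Previous quantitative results and novelty of the paper.}
Kipnis and Varadhan \cite{KV} proved the invariance principle for $X_t$; see also \cite{DFGW,KLO}. Their argument uses only the integrability of $K$ and gives no rate. Landim, Olla and Varadhan \cite{LOV} proved that $D$ is a smooth function of $\rho$. In the physics literature, explicit time-dependent calculations are available at leading order in the density of vacancies or of particles, where the problem reduces to two bodies; see \cite{BH} and, for Brownian particles, \cite{CF}.

The closest rigorous results that we know fall into two groups. The first concerns conservative dynamics without a tagged particle. Asymptotics of the type in Theorem~\ref{T1} were proved for zero-range processes in \cite{JLQY} and for non-gradient exclusion processes in \cite{GY}. Algebraic rates, with a small exponent, for the approximation of the bulk diffusion matrix were obtained in \cite{GGM,FGW}. The second group concerns a single random walk among static random conductances. There, variance decay was studied in \cite{Mo}, and the upper bound $t^{-d/2-1}$ is due to Gloria, Neukamm and Otto \cite{GNO}.

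For the tagged particle at a fixed density, we know of no earlier bound on $K$ better than the $o(1/t)$ that follows from integrability and monotonicity. Theorem~\ref{T2} gives the exponent and the amplitude.

\medskip
{\bf Relation to stochastic homogenization.}
Our method resembles in outline that of Ben-Artzi, Marahrens and Neukamm \cite{BMN}. They show that the regularized corrector of a non-symmetric difference equation has variance $O(1)$ for $d\ge3$ and $O(\log T)$ for $d=2$. Following \cite{NS,GO}, they use a spectral gap inequality to pass to the sensitivity of the solution to one site. Their key point is that this sensitivity can be estimated without scalar regularity theory. They treat the equation as a perturbation of a constant-coefficient one, a step they credit to Conlon and Spencer, and they use weights so close to trivial that the energy estimate survives.

This suits our problem. The sensitivity of $u_t$ to the site $x$ is itself a function of $\eta$. As a function of $x$ it therefore solves a system with infinitely many components, for which energy estimates are the natural tool. Our weight depends on the polynomial degree rather than on position. Weights of this kind were used for exclusion processes in \cite{LY,SVY,LOV}. We also borrow the Fourier representation from \cite{CN} and the idea of closing a Duhamel inequality from \cite{GNO}.

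The new ingredient is the identity of Lemma~\ref{L:sens}. It shows that, in Fourier variables, the exclusion between the perturbed site and the other particles is a divergence with an additional small factor $|k|$. The same cancellation underlies Dyson's theory of spin-wave interactions \cite{Dy}.

\medskip
{\bf Outline of the paper.}
Section~\ref{S:main} contains the setting, the theorems and a sketch of their proofs. The proofs are in Section~\ref{S:proofs}. They use a homogenization statement for the comparison operator, which is proved separately in Section~\ref{S:hom}. Section~\ref{S:app} gives the applications, and the appendix proves a path estimate.

\section{Main results and sketch of proof}\label{S:main}

\subsection{General framework}\label{S:frame}

{\bf Configurations and the generator.}
Let $\Z^d_*=\Z^d\setminus\{0\}$. Sums over $e$ run through the $2d$ unit vectors, and sums over $e>0$ through $e_1,\dots,e_d$. Sums over $b$ run through the unoriented nearest-neighbour bonds with both ends in $\Z^d_*$. We write $L^2$ for the complex $L^2$ space of $\av\cdot$, with scalar product $(f,g)=\av{f^*g}$ and norm $\|\cdot\|$. A function is \emph{local} if it depends on finitely many sites.

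Let $\sigma_b$ be the transposition of the ends of $b$, and put $S_bf(\eta)=f(\eta\circ\sigma_b)$. Put $\Theta_ef(\eta)=f(\tau_e\eta)$, where
\[
\tau_e\eta(x)=\eta(x+e)\quad(x\ne-e),\qquad \tau_e\eta(-e)=\eta(e).
\]
Let $c_e=1-\eta(e)$, also viewed as a multiplication operator. Let $F_ef(\eta)$ be the value of $f$ after $\eta(e)$ has been replaced by $1-\eta(e)$. Then
\begin{equation}\label{eq:rel}
\Theta_e^*=\Theta_e^{-1}=\Theta_{-e},\qquad c_e\Theta_e=\Theta_ec_{-e},\qquad F_e\Theta_e=\Theta_eF_{-e}.
\end{equation}
With $\nabla_b=1-S_b$, $\nabla_e=1-\Theta_e$ and $H_0=\sum_b\nabla_b$, we obtain $H=H_0+\sum_{e>0}\nabla_e^*c_e\nabla_e$. The quadratic forms of $H_0$ and $H$ are
\[
\cE_0(f)=\tfrac12\sum_b\|\nabla_bf\|^2,\qquad \cE(f)=\cE_0(f)+\sum_{e>0}\|c_e\nabla_ef\|^2 .
\]

{\bf Degree and spectral gap.}
The functions $\psi_A=\prod_{x\in A}(\eta(x)-\rho)/\sqrt\chi$, for finite $A\subset\Z^d_*$, form an orthonormal basis of $L^2$. Define the degree operator by $N\psi_A=|A|\psi_A$, and let $f_n$ be the component of $f$ of degree $n$. The operators $S_b$ and $\Theta_e$ permute the $\psi_A$ and commute with $N$. The operators $c_e$ and $F_e$ are bounded and change the degree by at most one.

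We have $0\le H_0\le4dN$, and $H-H_0$ is bounded. So $H$ is self-adjoint, with the local functions as a core, and $e^{-tH}$ is the transition semigroup of $\eta_t$; see \cite[Chapter 6]{KLO}. If $\cE_0(f)=0$, the coefficients of $f$ are invariant under finite permutations. Hence the kernel of $H$ consists of the constants.

Let $\partial_xf=f|_{\eta(x)=1}-f|_{\eta(x)=0}$; in particular $\partial_e$ refers to the site $x=e$. Since $\sqrt\chi\,\partial_x\psi_A=1_{x\in A}\psi_{A\setminus\{x\}}$, we have
\begin{equation}\label{eq:N}
\chi\|\partial_xf\|^2\le\|f\|^2,\qquad \chi\sum_x\|\partial_xf\|^2=\|N^{1/2}f\|^2,
\end{equation}
as well as the spectral gap inequality in the form
\begin{equation}\label{eq:SG}
\Var f=\chi\sum_x\big(\partial_xf,(N+1)^{-1}\partial_xf\big)\le\chi\sum_x\|\partial_xf\|^2 .
\end{equation}

{\bf The self-diffusion coefficient.}
For $f\in L^2$ let $\|f\|_{-1}\in[0,\infty]$ be the best constant in $|(g,f)|\le\|f\|_{-1}\cE(g)^{1/2}$. On functions with finite norm, the corresponding scalar product is $(f,g)_{-1}=\int_0^\infty(e^{-rH}f,g)\,dr$. For $\kappa\in\R^d$ put
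\[
V_\kappa=\sum_e(\kappa\cdot e)c_e=\sum_{e>0}(\kappa\cdot e)\nabla_e^*c_e ,
\]
so that $V=V_{e_1}$. The second expression shows that $\|V_\kappa\|_{-1}<\infty$. By the symmetries of the lattice,
\begin{equation}\label{eq:Vk}
\|V_\kappa\|_{-1}^2=(1-\rho-D)|\kappa|^2 .
\end{equation}
For real $f$ define
\[
\cQ_\rho(f)=\cE_0(f)+\sum_{e>0}\|c_e(e\cdot e_1-\nabla_ef)\|^2=1-\rho+\cE(f)-2(V,f).
\]
Then $D(\rho)=\inf_f\cQ_\rho(f)$, where the infimum may be taken over local functions or over the whole form domain. In particular $0\le D\le1-\rho$. We use the theorem of \cite{LOV} that $D\in C^\infty(0,1)$, and we need only differentiability.

The symbol $\lesssim$ hides constants that may depend on $d$, $\rho$ and the initial datum, but not on time or on the Fourier variable.

\subsection{Main results}

Throughout, $d\ge2$ and $\rho\in(0,1)$.

\begin{theorem}\label{T1}
Let $f$ be real and local, and let $\bar f(\rho)$ be its mean at density $\rho$. Then
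\[
\lim_{t\to\infty}t^{d/2}\Var(e^{-tH}f)=\frac{\chi\,\bar f'(\rho)^2}{(8\pi(1+D))^{d/2}} .
\]
\end{theorem}

\begin{theorem}\label{T2}
Let $\alpha=(1-D(\rho))/\rho-D'(\rho)$. Then $\alpha\ge1$ and
\[
\lim_{t\to\infty}t^{d/2+1}K(t)=a:=\frac{2\pi\chi\,\alpha^2}{(4\pi(1+D))^{d/2+1}} .
\]
\end{theorem}

\begin{remark}
We obtain no rate for these limits, and we claim no uniformity as $\rho\to0$ or $\rho\to1$. The restriction $d\ge2$ is needed: on $\Z$ the particles keep their order, and $X_t$ is of size $t^{1/4}$ \cite{Ar}.
\end{remark}

\subsection{Sketch of proof of Theorem~\ref{T1}}

By \eqref{eq:SG} it suffices to understand $U_t(x)=\partial_xu_t$. We compare its equation with the one in which $x$ is an independent random walker seen from the tagged particle. That system is translation invariant in $x$. Its Fourier symbol $\cA_k$ is an operator on $L^2$ with $\cA_k\gtrsim|k|^2$.

The difference between the two equations is a source in divergence form (Lemma~\ref{L:sens}). Its size is controlled by a quantity $[u_t]$ that contains a Dirichlet form (Lemma~\ref{L:size}). Duhamel's formula then gives, for mean-zero data,
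\[
\|u_t\|\lesssim(1+t)^{-d/4}+\int_0^t(t-s)^{-1/2}(1+t-s)^{-d/4}[u_s]\,ds .
\]
The quantity $[u_s]$ also contains powers of $N$, which the weighted estimate of Lemma~\ref{L:weight} removes at an arbitrarily small cost in the exponent. So $[u_s]$ decays faster than $\|u_s\|$ by a fixed power of $s$. Finitely many iterations show that the integral is of lower order.

\subsection{Sketch of proof of Theorem~\ref{T2}}

For $f=V$ the initial term gains a factor $t^{-1/2}$, and the same iteration yields $\|u_t\|\lesssim t^{-d/4-1/2}$. Now $[u_s]$ is integrable in time, and the source contributes at leading order. Proposition~\ref{P:hom} shows that, for $|k|\approx t^{-1/2}$, the Fourier transform of $U_t$ is close to a multiple of $ik_1e^{-(1+D)|k|^2t}$. The multiple is a quadratic expression in the gradient of the corrector. Differentiating the variational formula for $D$ identifies it as $\alpha$.

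\section{Auxiliary results and proofs}\label{S:proofs}

\subsection{Well-posedness in weighted spaces}

The rate $c_e$ can vanish, so $\cE$ does not directly control $\nabla_ef$. The following substitute plays the role that Hardy's inequality has in \cite{BMN}. Estimates of this kind appear in \cite{LOV}; a proof is given in the appendix.

\begin{lemma}\label{L:path}
If $f$ has degree $n$, then $\|\nabla_ef\|^2\le48\,n\,\cE_0(f)$.
\end{lemma}

Let $\cS$ be the intersection of the domains of all powers of $N$.

\begin{lemma}\label{L:weight}
For every $m\in\mathbb N$ there is $C<\infty$ such that
\[
\sup_{t\ge0}\|N^me^{-tH}f\|\le C\|(N+1)^mf\|\qquad\text{for all local }f.
\]
\end{lemma}

\begin{proof}
Let $w_n=(n_0+\min\{n,M\})^m$, with $n_0\ge1$ to be chosen, and let $W$ be multiplication by $w_n$ in degree $n$. This operator is bounded and commutes with $H_0$ and $\nabla_e$. For $u=e^{-tH}f$,
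\[
-\frac12\frac d{dt}\|Wu\|^2=\cE_0(Wu)+\sum_{e>0}\operatorname{Re}(W^2\nabla_eu,c_e\nabla_eu).
\]
Put $z=\nabla_eWu$ and $r_n=w_{n+1}/w_n$. As $c_e$ is symmetric and changes the degree by at most one,
\[
\operatorname{Re}(W^2\nabla_eu,c_e\nabla_eu)=(z,c_ez)+\sum_n(r_n+r_n^{-1}-2)\operatorname{Re}(z_{n+1},c_ez_n).
\]
The first term is non-negative. Moreover $0\le r_n+r_n^{-1}-2\le(r_n-1)^2\le C_m(n_0+n)^{-2}$. By Lemma~\ref{L:path}, the sum is therefore at least
\[
-C_m'\sum_n\frac{\|z_n\|^2}{(n_0+n)^2}\ \ge\ -48\,C_m'\sum_n\frac{n\,\cE_0((Wu)_n)}{(n_0+n)^2}\ \ge\ -\frac{48\,C_m'}{n_0}\cE_0(Wu).
\]
For $n_0=48\,d\,C_m'+1$ we conclude that $\|Wu\|$ is non-increasing. Let $M\to\infty$.
\end{proof}

Since $H$ maps local functions to local functions, the lemma also applies to $Hf$ and $H^2f$. Hence $t\mapsto e^{-tH}f$ is continuously differentiable with values in the domain of each $N^m$.

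\subsection{Sensitivity and Green's function estimates}

Let $\cK$ be the space of square integrable maps $[-\pi,\pi]^d\to L^2$, for the measure $dk/(2\pi)^d$. By \eqref{eq:N} and Plancherel's theorem, each $u\in\cS$ defines
\[
\widehat{\partial u}(k)=\sum_{x\ne0}e^{-ik\cdot x}\partial_xu\ \in\cK .
\]
Put $\omega(k)=2\sum_j(1-\cos k_j)$. The comparison operator $\cA$ acts on $\cK$ by
\[
\cA_k=\omega(k)+H_0+\sum_ec_e(1-e^{-ik\cdot e}\Theta_e).
\]
By \eqref{eq:rel}, $\cA_k$ is self-adjoint on the domain of $H_0$, and
\[
(g,\cA_kg)=\omega(k)\|g\|^2+\cE_0(g)+\sum_{e>0}\|c_e(1-e^{-ik\cdot e}\Theta_e)g\|^2 .
\]
Since $|e^{-ik\cdot e}-1|\le|k|$ and $\omega(k)\gtrsim|k|^2$, it follows that
\begin{equation}\label{eq:coer}
\cE(g)+|k|^2\|g\|^2\lesssim(g,\cA_kg).
\end{equation}

\begin{lemma}\label{L:sens}
For $u\in\cS$ we have $\widehat{\partial(Hu)}=\cA\,\widehat{\partial u}-\cR u$ in $\cK$, where
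\[
\cR u(k)=R(u)+\sum_e(e^{-ik\cdot e}-1)h_e(u)+\Pi u(k)
\]
and
\begin{align*}
R(u)&=\sum_eF_e\nabla_eu=\sum_{e>0}\nabla_e^*F_e\nabla_eu,\\
h_e(u)&=F_e\nabla_eu+\partial_eu+c_e\Theta_e\partial_{-e}u,\\
\Pi u(k)&=\sum_{b=\{x,y\}}(e^{-ik\cdot x}-e^{-ik\cdot y})\,\nabla_b(\partial_xu-\partial_yu).
\end{align*}
\end{lemma}

\begin{proof}
The two expressions for $R(u)$ agree because, by \eqref{eq:rel},
\begin{equation}\label{eq:anti}
F_{-e}\nabla_{-e}u=-\Theta_{-e}F_e\nabla_eu .
\end{equation}
Every term in the claimed identity is continuous from the domain of $N^2$ to $\cK$, so we may assume that $u$ is local. Write $U(x)=\partial_xu$ and $\hat U=\widehat{\partial u}$.

{\bf Step 1.} Exchanges. We have $\partial_xS_bu=S_bU(\sigma_bx)$. Hence
\[
\partial_xH_0u=H_0U(x)+\sum_{y\sim x,\,y\ne0}\big(U(x)-U(y)\big)-\sum_{y\sim x,\,y\ne0}\nabla_{\{x,y\}}\big(U(x)-U(y)\big).
\]
The middle term is the lattice Laplacian, with positive sign and with the bonds at the origin removed. Taking Fourier transforms gives
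\[
\widehat{\partial(H_0u)}=(H_0+\omega(k))\hat U-\sum_e(e^{-ik\cdot e}-1)U(e)-\Pi u(k).
\]

{\bf Step 2.} Jumps of the tagged particle. Put $w=\nabla_eu$ and $w^0=w|_{\eta(e)=0}$. For $x\ne0,e$ we have $\partial_x(c_ew)=c_e(U(x)-\Theta_eU(x-e))$, while $\partial_e(c_ew)=-w^0$. Summing against $e^{-ik\cdot x}$,
\[
\widehat{\partial(c_ew)}=c_e(1-e^{-ik\cdot e}\Theta_e)\hat U-\Big(e^{-ik\cdot e}\big(c_eU(e)+w^0\big)-c_e\Theta_eU(-e)\Big).
\]
Now $\partial_ew=U(e)-\Theta_eU(-e)$ and $F_ew=c_e\partial_ew+w^0$. The large bracket therefore equals
\[
e^{-ik\cdot e}F_ew+(e^{-ik\cdot e}-1)c_e\Theta_eU(-e).
\]
Sum over $e$ and add the result of Step~1.
\end{proof}

We measure the source by
\[
[u]^2:=\cE_0(Nu)+\|Nu\|\,\cE_0(Nu)^{1/2}.
\]

\begin{lemma}\label{L:size}
For $u\in\cS$,
\[
\|\nabla_eu\|+\|h_e(u)\|+\|R(u)\|_{-1}\lesssim[u].
\]
For local $u$, also $\|\Pi u(k)\|_{-1}\lesssim|k|\,[u]$. The constants depend only on $d$ and $\rho$.
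\end{lemma}

\begin{proof}
{\bf Step 1.} We claim that
\begin{equation}\label{eq:agmon}
\|\partial_eu\|^2+\sum_{b=\{x,y\}}\|\partial_x\partial_yu\|^2\lesssim[u]^2 .
\end{equation}
Every square summable real sequence satisfies
\[
p_0^2\le2\Big(\sum_{j\ge0}p_j^2\Big)^{1/2}\Big(\sum_{j\ge0}(p_{j+1}-p_j)^2\Big)^{1/2}.
\]
For a bond $b'=\{z,z'\}$ and any $g$ we have $\partial_z\nabla_{b'}g=\partial_zg-S_{b'}\partial_{z'}g$. By \eqref{eq:N},
\begin{equation}\label{eq:kato}
\big|\,\|\partial_zg\|-\|\partial_{z'}g\|\,\big|\le\chi^{-1/2}\|\nabla_{b'}g\| .
\end{equation}
Taking $p_j=\|\partial_{(j+1)e}u\|$ gives $\|\partial_eu\|^2\lesssim\|N^{1/2}u\|\,\cE_0(u)^{1/2}\le[u]^2$.

For a bond $b$, label its ends $x,y$ so that the half-line $y_j=y+j(y-x)$, $j\ge0$, avoids the origin. Take $p_j=\|\partial_{y_j}\partial_xu\|$ and use \eqref{eq:kato} with $g=\partial_xu$ and $b'=\{y_j,y_{j+1}\}$. Since $x\notin b'$, the operators $\partial_x$ and $\nabla_{b'}$ commute. Each of the pairs $(x,y_j)$ and $(x,b')$ determines $(b,j)$. The Cauchy--Schwarz inequality and \eqref{eq:N} thus give
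\begin{align*}
\sum_b\|\partial_x\partial_yu\|^2&\lesssim\Big(\sum_{x\ne z}\|\partial_z\partial_xu\|^2\Big)^{1/2}\Big(\sum_{x,b'}\|\partial_x\nabla_{b'}u\|^2\Big)^{1/2}\\
&\lesssim\|Nu\|\,\cE_0(N^{1/2}u)^{1/2}\le[u]^2.
\end{align*}

{\bf Step 2.} The terms at the origin. Applying Lemma~\ref{L:path} in each degree,
\[
\|(N+1)^{1/2}F_e\nabla_eu\|\lesssim\|(N+1)^{1/2}\nabla_eu\|\lesssim\cE_0(Nu)^{1/2}\le[u].
\]Together with \eqref{eq:agmon}, this bounds $\nabla_eu$ and $h_e(u)$. By Lemma~\ref{L:path} again,
\[
|(g,R(u))|\le\sum_{e>0}\sum_n\|\nabla_eg_n\|\,\|(F_e\nabla_eu)_n\|\lesssim\cE_0(g)^{1/2}\sum_{e>0}\|N^{1/2}F_e\nabla_eu\|\lesssim\cE(g)^{1/2}[u].
\]

{\bf Step 3.} The exclusion term. Writing $u$ as a polynomial in $\eta(x)$ and $\eta(y)$ shows that
\[
q_b:=\nabla_b(\partial_xu-\partial_yu)=2(\eta(y)-\eta(x))\,\partial_x\partial_yu .
\]
Since $\nabla_bq_b=2q_b$, we have $(g,q_b)=\frac12(\nabla_bg,q_b)$. By \eqref{eq:agmon},
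\[
|(g,\Pi u(k))|\le\frac{|k|}2\sum_b\|\nabla_bg\|\,\|q_b\|\lesssim|k|\,\cE_0(g)^{1/2}[u].\qedhere
\]
\end{proof}

The next lemma is our Green's function estimate. Put $G(r)=r^{-1/2}(1+r)^{-d/4}$.

\begin{lemma}\label{L:green}
There is $c_0>0$ such that for all $r>0$, $k\in[-\pi,\pi]^d$ and $f\in L^2$,
\begin{equation}\label{eq:smooth}
\|e^{-r\cA_k}f\|\le e^{-c_0r|k|^2}\|f\|,\qquad \|e^{-r\cA_k}f\|\lesssim r^{-1/2}e^{-c_0r|k|^2}\|f\|_{-1}.
\end{equation}
For $u\in\cS$,
\begin{equation}\label{eq:green}
\|e^{-r\cA}\cR u\|_\cK\lesssim G(r)[u],\qquad \|e^{-r\cA}\Pi u\|_\cK\lesssim(1+r)^{-1/2}G(r)[u].
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:smooth} holds because $\cA_k\ge\omega(k)$. By \eqref{eq:coer}, for every $g$,
\[
|(g,e^{-r\cA_k}f)|\lesssim\|f\|_{-1}\|\cA_k^{1/2}e^{-r\cA_k}g\|\le\|f\|_{-1}\,r^{-1/2}e^{-r\omega(k)/2}\|g\| ,
\]
which is the second. For local $u$, combine \eqref{eq:smooth} with Lemma~\ref{L:size} and integrate in $k$, using
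\[
\int_{[-\pi,\pi]^d}|k|^{2j}e^{-2c_0r|k|^2}dk\lesssim(1+r)^{-d/2-j},\qquad j=0,1 .
\]
This gives \eqref{eq:green}, which extends to $\cS$ by density.
\end{proof}

\subsection{The spectral gap inequality revisited}

Let $f$ be local with $\av f=0$, and put $u_t=e^{-tH}f$ and $\hat U_t=\widehat{\partial u_t}$. By Lemma~\ref{L:weight}, $\hat U_t$ is continuously differentiable in $\cK$ and is continuous with values in the domain of $\cA$. By Lemma~\ref{L:sens} it solves $\partial_t\hat U_t+\cA\hat U_t=\cR u_t$. Therefore
\begin{equation}\label{eq:duh}
\hat U_t=e^{-t\cA}\hat U_0+I_t,\qquad I_t=\int_0^te^{-(t-s)\cA}\cR u_s\,ds .
\end{equation}
In Fourier variables, \eqref{eq:SG} reads
\begin{equation}\label{eq:SGF}
\|u_t\|^2=\chi\big(\hat U_t,(N+1)^{-1}\hat U_t\big)_\cK\le\chi\|\hat U_t\|_\cK^2 .
\end{equation}
Put $\gamma=\frac d4+\frac12$, and note that $\gamma\ge1$.

\begin{lemma}\label{L:boot}
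Suppose that $\|u_t\|\lesssim(1+t)^{-\beta}$ for some $\beta\ge0$. Then
\[
[u_t]\lesssim(1+t)^{-\beta-1/5},\qquad \|I_t\|_\cK\lesssim(1+t)^{-\min\{\beta+1/6,\,\gamma\}} .
\]
\end{lemma}

\begin{proof}
By the spectral theorem,
\[
\cE_0(u_t)\le\cE(u_t)\le\min\{\cE(f),\,t^{-1}\|u_{t/2}\|^2\}\lesssim(1+t)^{-2\beta-1}.
\]
H\"older's inequality for the sum over degrees gives
\[
\|Nu\|\le\|u\|^{1-\frac1m}\|N^mu\|^{\frac1m},\qquad \cE_0(Nu)\le\cE_0(u)^{1-\frac1m}\cE_0(N^mu)^{\frac1m}.
\]
For $u=u_t$ the last factors are bounded, by Lemma~\ref{L:weight} and $H_0\le4dN$. Hence
\[
[u_t]^2\lesssim(1+t)^{-(2\beta+\frac12)(1-\frac1m)},
\]
and the first claim follows by taking $m$ large.

For the second claim we may assume $t\ge2$. We use \eqref{eq:green} and split the integral at $t/2$. Since $\int_0^tG\lesssim\log t$,
\begin{equation}\label{eq:late}
\int_{t/2}^tG(t-s)[u_s]\,ds\lesssim t^{-\beta-1/5}\log t .
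\end{equation}
The remaining part is bounded by a multiple of $t^{-\gamma}\int_0^t(1+s)^{-\beta-1/5}ds$. This is $O(t^{-\gamma})$ if $\beta>4/5$. Otherwise it is $O(t^{-\beta-1/5}\log t)$, because $\gamma\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}

Subtracting a constant from $f$ does not change $\partial_xf$, so we may use the notation above.

{\bf Step 1.} Upper bound. Since $f$ is local, $\hat U_0(k)$ is bounded. By \eqref{eq:smooth}, $\|e^{-t\cA}\hat U_0\|_\cK\lesssim(1+t)^{-d/4}$. The hypothesis of Lemma~\ref{L:boot} holds for $\beta=0$. If it holds for $\beta$, then by \eqref{eq:duh} and \eqref{eq:SGF} it holds for $\min\{\beta+1/6,d/4\}$. After finitely many steps we reach $\beta=d/4$. One more application of the lemma gives $\|I_t\|_\cK=o(t^{-d/4})$.

{\bf Step 2.} The limit. Put $k=\kappa/\sqrt t$, and extend functions of $k$ by zero outside $[-\pi,\pi]^d$. As $t\to\infty$, $\hat U_0(k)$ tends to $\sum_x\partial_xf$, whose mean is $\bar f'(\rho)$. By Proposition~\ref{P:hom} below,
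\[
e^{-t\cA_k}\hat U_0(k)\to\bar f'(\rho)\,e^{-(1+D)|\kappa|^2}\qquad\text{in }L^2 .
\]
The norm of the left-hand side is at most a multiple of $e^{-c_0|\kappa|^2}$. Together with Step~1, this shows that $\hat U_t(\kappa/\sqrt t)$ has the same limit in $L^2(\R^d;L^2)$. The limit does not depend on $\eta$, so $(N+1)^{-1}$ acts on it as the identity. Thus \eqref{eq:SGF} yields
\[
t^{d/2}\|u_t\|^2\to\chi\bar f'(\rho)^2\int_{\R^d}e^{-2(1+D)|\kappa|^2}\frac{d\kappa}{(2\pi)^d}=\frac{\chi\bar f'(\rho)^2}{(8\pi(1+D))^{d/2}} .\tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{T2}}

Let $u_t=e^{-tH}V$, so that $K(2t)=\|u_t\|^2$.

{\bf Step 1.} Upper bound. Here $\hat U_0(k)=2i\sin k_1$, so $\|e^{-t\cA}\hat U_0\|_\cK\lesssim(1+t)^{-\gamma}$. The iteration in the previous proof now continues up to $\beta=\gamma$. We obtain
\begin{equation}\label{eq:decay}
\|u_t\|\lesssim(1+t)^{-\gamma},\qquad [u_t]\lesssim(1+t)^{-\gamma-1/5},\qquad\int_0^\infty[u_s]\,ds<\infty .
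\end{equation}

{\bf Step 2.} The limit. We claim that, in $L^2(\R^d;L^2)$,
\begin{equation}\label{eq:lim}
\sqrt t\,\hat U_t(\kappa/\sqrt t)\to i\,\ell(\kappa)\,e^{-(1+D)|\kappa|^2},
\end{equation}
where $\ell$ is the linear function
\[
\ell(\kappa)=2\kappa_1+\int_0^\infty\Big((V_\kappa,R(u_s))_{-1}-\sum_e(\kappa\cdot e)\av{h_e(u_s)}\Big)ds .
\]
Terms of size $o(t^{-\gamma})$ in $\cK$ do not affect \eqref{eq:lim}. By \eqref{eq:late} with $\beta=\gamma$, we may discard the times $s\ge t/2$ in \eqref{eq:duh}. By the second bound in \eqref{eq:green} and by \eqref{eq:decay}, we may then discard $\Pi u_s$. With $k=\kappa/\sqrt t$, what remains is
\[
\sqrt t\,e^{-t\cA_k}\,2i\sin k_1+\int_0^{t/2}\sqrt t\,e^{-(t-s)\cA_k}\Big(R(u_s)+\sum_e(e^{-ik\cdot e}-1)h_e(u_s)\Big)ds .
\]
For fixed $s$ and $\kappa$, Proposition~\ref{P:hom} gives the limit of each term. By Lemma~\ref{L:size} and \eqref{eq:smooth}, the integrand has norm at most a multiple of $[u_s](1+|\kappa|)e^{-c_0|\kappa|^2/2}$. Dominated convergence proves \eqref{eq:lim}.

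For $j\ne1$, the reflection of the $j$-th coordinate leaves $u_t$ invariant. So the limit in \eqref{eq:lim} is even in $\kappa_j$, and $\ell(\kappa)=\ell(e_1)\kappa_1$. By \eqref{eq:SGF},
\[
t^{d/2+1}K(2t)\to\chi\,\ell(e_1)^2\int_{\R^d}\kappa_1^2e^{-2(1+D)|\kappa|^2}\frac{d\kappa}{(2\pi)^d}=\frac{2\pi\chi\,\ell(e_1)^2}{(8\pi(1+D))^{d/2+1}} .
\]
It remains to prove that $\ell(e_1)=\alpha\ge1$.

{\bf Step 3.} Evaluation of $\ell(e_1)$. By Lemma~\ref{L:size} and \eqref{eq:decay}, the integral $v_e=\int_0^\infty\nabla_eu_s\,ds$ converges in $L^2$. For $u\in\cS$,
\[
(V,R(u))_{-1}=\int_0^\infty(u_r,R(u))\,dr=\sum_{e>0}(v_e,F_e\nabla_eu).
\]
Next put
\[
\mu(u)=\av{\partial_{e_1}u}-\av{\partial_{-e_1}u}=\av{\partial_{e_1}\nabla_{e_1}u}=-\chi^{-1}(V,u).
\]
We have $F_ew=w+(1-2\eta(e))\partial_ew$ and $\av{\nabla_eu}=0$. Together with \eqref{eq:anti}, this gives
\begin{equation}\label{eq:flip}
\av{F_{\pm e_1}\nabla_{\pm e_1}u}=\pm(1-2\rho)\mu(u).
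\end{equation}
Moreover $\av{c_e\Theta_e\partial_{-e}u}=(1-\rho)\av{\partial_{-e}u}$. Therefore
\[
\av{h_{e_1}(u)}-\av{h_{-e_1}(u)}=2(1-2\rho)\mu(u)+\rho\mu(u)=(2-3\rho)\mu(u).
\]
Let $M=\int_0^\infty\mu(u_s)\,ds=-(1-\rho-D)/\chi$. We have shown that
\begin{equation}\label{eq:ell}
\ell(e_1)=2+\sum_{e>0}(v_e,F_ev_e)-(2-3\rho)M .
\end{equation}

{\bf Step 4.} The derivative of $D$. Put $Z_e=e\cdot e_1-v_e$. We claim that
\begin{equation}\label{eq:Dprime}
D'(\rho)=-\sum_{e>0}(Z_e,F_eZ_e).
\end{equation}
Identify the $L^2$ spaces at different densities through their bases $(\psi_A)$. Then the constant function and the operators $S_b$, $\Theta_e$ do not depend on the density. The operators $c_e$ and $F_e$ act only at the site $e$. In the basis $(1,\psi_{\{e\}})$ their matrices are
\[
c_e(\rho)=\begin{pmatrix}1-\rho&-\sqrt\chi\\-\sqrt\chi&\rho\end{pmatrix},\qquad
F_e=\begin{pmatrix}1&(1-2\rho)/\sqrt\chi\\0&-1\end{pmatrix}.
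\]
Thus $\frac d{d\rho}c_e=-\frac12(F_e+F_e^*)$.

Let $\varphi_T=\int_0^Tu_s\,ds$. By the spectral theorem, $\cQ_\rho(\varphi_T)\to D(\rho)$ as $T\to\infty$. Also $\nabla_e\varphi_T\to v_e$ in $L^2$. Using the coefficients of $\varphi_T$ as a test function at another density $\rho'$ gives
\[
D(\rho')\le D(\rho)+\sum_{e>0}\big(Z_e,(c_e(\rho')-c_e(\rho))Z_e\big).
\]
Both sides are differentiable in $\rho'$ and agree at $\rho'=\rho$. So their derivatives agree there, which is \eqref{eq:Dprime}.

By \eqref{eq:flip} we have $\av{F_{e_1}v_{e_1}}=(1-2\rho)M$, while $\av{v_{e_1}}=0$. Expanding \eqref{eq:Dprime},
\[
\sum_{e>0}(v_e,F_ev_e)=-D'-1+(1-2\rho)M .
\]
Insert this into \eqref{eq:ell}:
\[
\ell(e_1)=1-D'-(1-\rho)M=1-D'+\frac{1-\rho-D}\rho=\alpha .
\]

{\bf Step 5.} Positivity. Let $\rho<\rho'$. Couple $\eta\le\eta'$ with these densities so that the pairs $(\eta(x),\eta'(x))$ are independent and identically distributed. For real local $f$ put $g(\eta')=\EE[f(\eta)\,|\,\eta']$. This conditional expectation commutes with $S_b$ and $\Theta_e$. Jensen's inequality and $1-\eta'(e)\le1-\eta(e)$ give $\cQ_{\rho'}(g)\le\cQ_\rho(f)$. Hence $D$ is non-increasing. Since $D\le1-\rho$, we conclude that $\alpha\ge(1-D)/\rho\ge1$. \qed

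\section{Homogenization of the comparison operator}\label{S:hom}

The following is a semigroup form of the central limit theorem of \cite{KV}, extended to sources in divergence form. From Section~\ref{S:proofs} its proof uses only \eqref{eq:smooth}.

\begin{proposition}\label{P:hom}
Fix $\kappa\in\R^d$ and put $Q^\eps_r=\exp(-r\eps^{-2}\cA_{\eps\kappa})$. Let $h,R\in L^2$ with $\|R\|_{-1}<\infty$. As $\eps\to0$,
\[
Q_r^\eps h\to\av h\,e^{-r(1+D)|\kappa|^2},\qquad \eps^{-1}Q_r^\eps R\to i\,(V_\kappa,R)_{-1}\,e^{-r(1+D)|\kappa|^2},
\]
in $L^2$ and locally uniformly in $r\in(0,\infty)$.
\end{proposition}

\begin{proof}
Write $k=\eps\kappa$ and $g_r^\eps=Q_r^\eps1$. The limits in Steps 1 and 2 are locally uniform in $r>0$.

{\bf Step 1.} We show that $Q_r^\eps h-\av hg_r^\eps\to0$. For $\zeta$ in the domain of $H$,
\[
H\zeta=\cA_k\zeta-\omega(k)\zeta+\sum_e(e^{-ik\cdot e}-1)c_e\Theta_e\zeta .
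\]
The operator $Q_r^\eps$ is a contraction, and $Q^\eps_r\cA_k$ has norm at most $\eps^2/r$. With $B=\sum_e(\kappa\cdot e)c_e\Theta_e$, we obtain
\begin{equation}\label{eq:B}
Q_r^\eps H\zeta=-i\eps\,Q_r^\eps B\zeta+O\big(\eps^2(1+r^{-1})\|\zeta\|\big).
\end{equation}
In particular $Q_r^\eps H\zeta\to0$. The range of $H$ is dense among the functions of mean zero, so the claim follows.

{\bf Step 2.} We show that $\eps^{-1}Q_r^\eps R-i(V_\kappa,R)_{-1}g_r^\eps\to0$. By \eqref{eq:rel},
\[
\av{B\zeta}=-(V_\kappa,\zeta)=-(V_\kappa,H\zeta)_{-1}.
\]
So for $R=H\zeta$ the claim follows from \eqref{eq:B} and Step~1. In general, take $\zeta=(\delta+H)^{-1}R$. By the spectral theorem, $\|R-H\zeta\|_{-1}\to0$ as $\delta\to0$. By \eqref{eq:smooth}, every $f$ satisfies
\begin{equation}\label{eq:unif}
\|\eps^{-1}Q_r^\eps f\|\lesssim r^{-1/2}\|f\|_{-1}
\end{equation}
uniformly in $\eps$. The claim therefore passes to the limit $\delta\to0$.

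{\bf Step 3.} We identify the limit of $g_r^\eps$. We have $\partial_rg_r^\eps=-\eps^{-2}Q_r^\eps\cA_k1$ and
\[
\cA_k1=i\eps V_\kappa+\eps^2\Big(|\kappa|^2+\frac12\sum_e(\kappa\cdot e)^2c_e\Big)+O(\eps^3).
\]
The bracket has mean $(2-\rho)|\kappa|^2$. By Steps 1 and 2 and by \eqref{eq:Vk},
\[
\partial_rg_r^\eps=-\big((2-\rho)|\kappa|^2-\|V_\kappa\|_{-1}^2\big)g_r^\eps+\xi_r^\eps=-(1+D)|\kappa|^2g_r^\eps+\xi_r^\eps ,
\]
where $\|\xi_r^\eps\|\to0$ for each $r>0$. By \eqref{eq:unif}, $\|\xi_r^\eps\|\lesssim1+r^{-1/2}$. Variation of constants and dominated convergence give $g_r^\eps\to e^{-r(1+D)|\kappa|^2}$, uniformly for bounded $r$.
\end{proof}

\section{Applications}\label{S:app}

\subsection{The corrector and the mean square displacement}

Let $\phi_T=(\frac1T+H)^{-1}V$ be the regularized corrector, and let $a$ be the constant of Theorem~\ref{T2}. We find the same dichotomy between $d=2$ and $d\ge3$ as \cite{BMN} does for static coefficients.

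\begin{corollary}
\begin{itemize}
\item[(a)] If $d=2$, then $\av{\phi_T^2}=(a+o(1))\log T$, the equation $H\phi=V$ has no solution in $L^2$, and
\[
\EE\big[(X_t^1)^2\big]=2Dt+(2a+o(1))\log t .
\]
\item[(b)] If $d\ge3$, then $\phi_T$ converges in $L^2$ to the mean-zero solution $\phi$ of $H\phi=V$, and
\[
\EE\big[(X_t^1)^2\big]=2Dt+2\av{\phi^2}-\Big(\frac{8a}{d(d-2)}+o(1)\Big)t^{1-d/2}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
By the spectral theorem, $\av{\phi_T^2}=\int_0^\infty se^{-s/T}K(s)\,ds$. Likewise, $V$ is in the range of $H$ if and only if $\int_0^\infty sK(s)\,ds<\infty$. In that case $\phi_T\to\phi$ and the integral equals $\av{\phi^2}$.

The classical identity \eqref{eq:msd} follows by expanding $\EE[e^{-ik\cdot X_t}]=(1,e^{-t(\cA_k-\omega(k))}1)$ to second order in $k$. It can be rewritten as
\[
\EE\big[(X^1_t)^2\big]=2Dt+2\int_0^\infty\min\{s,t\}K(s)\,ds .
\]
Now insert $K(s)=(a+o(1))s^{-d/2-1}$.
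\end{proof}

\subsection{A quenched invariance principle}

The convergence proved in \cite{KV} holds in probability with respect to the initial configuration. It is well known that a polynomial rate improves such a statement to an almost sure one, and we give the argument.

\begin{corollary}
For almost every $\eta$, the law of $(\eps X_{t/\eps^2})_{t\ge0}$ given $\eta_0=\eta$ converges, as $\eps\to0$, to that of a Brownian motion with covariance $2D\,\mathrm{Id}$.
\end{corollary}

\begin{proof}
{\bf Step 1.} Martingale approximation. Let $u_t=e^{-tH}V$ and $\varphi_T=\int_0^Tu_s\,ds$. Then $|\varphi_T|\le T$ and $H\varphi_T=V-u_T$. So
\[
M_t^T=X^1_t+\varphi_T(\eta_t)-\varphi_T(\eta_0)-\int_0^tu_T(\eta_s)\,ds
\]
is a martingale. For $T'\ge T\ge1$, Theorem~\ref{T2} gives
\[
\frac1{2t}\,\EE\big[|M_t^{T'}-M_t^T|^2\big]=\cE(\varphi_{T'}-\varphi_T)\le\|u_T\|_{-1}^2=\int_{2T}^\infty K(s)\,ds\lesssim\frac1T .
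\]
Hence $M^T$ converges to a square integrable martingale $M^{(1)}$, which is an additive functional of the process. We use Doob's inequality together with the bound
\[
\EE\Big[\sup_{t\le n}\Big|\int_0^tg(\eta_s)\,ds\Big|^2\Big]\le24\,n\,\|g\|_{-1}^2
\]
from \cite[Lemma 2.4]{KLO}. They yield
\[
\EE\Big[\sup_{t\le n}|X^1_t-M^{(1)}_t|^2\Big]\lesssim T^2+\frac nT ,
\]
which is $O(n^{2/3})$ for $T=n^{1/3}$. The same construction in each coordinate gives a vector martingale $M$. By the Borel--Cantelli lemma along $n=2^j$, almost surely $\sup_{t\le n}|X_t-M_t|=o(\sqrt n)$. By \eqref{eq:msd} and symmetry, $M_1$ has covariance $2D\,\mathrm{Id}$.

{\bf Step 2.} Conclusion. The chain $(\eta_j)_{j\in\mathbb N}$ is ergodic, because $e^{-H}f=f$ forces $f$ to be constant. The conditional covariance of $M_{j+1}-M_j$ given the past is an integrable function of $\eta_j$, and so are its truncated conditional second moments. By Birkhoff's theorem, for almost every $\eta_0$ the averaged conditional covariances converge to $2D\,\mathrm{Id}$ and the conditional Lindeberg condition holds. The martingale invariance principle \cite{He} therefore applies to $(M_j)$. Finally, the jump rate of $X$ is bounded, so $X$ moves by at most $O(\log n)$ on each unit time interval in $[0,n]$, almost surely.
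\end{proof}

\appendix
\section{Proof of Lemma~\ref{L:path}}

Write $f=\sum_{|A|=n}f(A)\psi_A$. We have $\Theta_e\psi_A=\psi_{\theta A}$, where $\theta y=y+e$ for $y\ne-e$ and $\theta(-e)=e$. Hence
\[
\|\nabla_ef\|^2=\sum_A|f(\theta A)-f(A)|^2,\qquad \cE_0(f)=\frac12\sum_b\sum_A|f(\sigma_bA)-f(A)|^2 .
\]
By density we may assume that $f$ is local. Then only subsets $A$ of some finite set $\Lambda\subset\Z^d_*$ contribute to the first sum.

{\bf Step 1.} Writing $\theta$ as a product of exchanges. Consider a line parallel to $e$ that meets $\Lambda$. Choose points $x_0,\dots,x_p$ of $\Z^d_*$ on it, with $x_{i-1}=\theta x_i$ and $x_0\notin\Lambda$, that include all points of $\Lambda$ on the line. Apply the transpositions $(x_0\,x_1),(x_1\,x_2),\dots$ in this order. For $i\ge1$, the point that starts at $x_i$ is moved exactly once and ends at $\theta x_i$.

All these transpositions are along bonds, except for $(e\ {-e})$ on the line through the origin. Since $d\ge2$, the sites $e$ and $-e$ are joined by a path of four bonds in $\Z^d_*$. So this transposition is a product of seven transpositions along bonds, each bond being used at most twice.

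Treating the lines one after another, we obtain bonds $b_1,\dots,b_J$ with three properties. The product $\sigma_{b_J}\cdots\sigma_{b_1}$ agrees with $\theta$ on $\Lambda$. Each bond occurs at most three times. Each point starting in $\Lambda$ is moved at most eight times.

{\bf Step 2.} Conclusion. For $A\subset\Lambda$ put $A_0=A$ and $A_j=\sigma_{b_j}A_{j-1}$. At most $8n$ indices $j$ satisfy $A_j\ne A_{j-1}$. By the Cauchy--Schwarz inequality,
\[
|f(\theta A)-f(A)|^2\le8n\sum_j|f(\sigma_{b_j}A_{j-1})-f(A_{j-1})|^2 .
\]
For each $j$ the map $A\mapsto A_{j-1}$ is injective. Summing over $A$ therefore gives
\[
\|\nabla_ef\|^2\le8n\cdot3\cdot2\,\cE_0(f).\tag*{\qed}
\]

\end{document}
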